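\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title{On Watkins' conjecture over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Watkins conjectured that the modular degree of a rational elliptic curve of rank $r$ is a multiple of $2^r$. We consider the same question for Shimura curves over an arbitrary totally real field $F$. For semistable modular elliptic curves we prove the divisibility up to a factor depending only on $F$. We prove the corresponding statement for modular abelian varieties of any dimension whose Hecke order is maximal at $2$. We also show that the exact divisibility holds for $100\%$ of the elliptic curves over $F$.
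\end{abstract}

\maketitle

\section{Introduction and preliminaries}

An elliptic curve $E/\Q$ of conductor $N$ is covered by $X_0(N)$, and the least degree of such a covering is its \emph{modular degree} $m_E$. On numerical grounds, Watkins \cite[Conjecture~4.1]{Wat} predicted that $\ord_2(m_E)\geq\rank E(\Q)$. Dummigan and Krishnamoorthy \cite{DK} considered the same inequality for modular abelian varieties.

The case of odd modular degree was studied by Calegari and Emerton \cite{CE}, Yazdani \cite{Yaz}, and Kazalicki and Kohen \cite{KK}. The last paper works with the eigenvector $v_E$ in a Brandt module. Along the same lines, Kazalicki and Slijep\v{c}evi\'c \cite{KS} settled the curves of prime conductor, rank two and root number $+1$. For certain curves with a rational point of order two the conjecture is proved in \cite{EP} and \cite{CP}. Dummigan \cite{Dum} found a mechanism that applies to any rank: a squaring map sends rational points to the Selmer group of the symmetric square. He deduced cases of the conjecture from an unproved $2$-adic $R=\T$ theorem, and he showed that the usual Taylor--Wiles method does not supply that theorem.

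In this paper we make this mechanism unconditional, over any totally real field $F$. Let $d=[F:\Q]$. Let $f$ be a Hilbert newform of parallel weight $2$, trivial central character and level $\n$, with eigenvalues $a_v$, and put $\OO_f=\Z[a_v: v\nmid 2\n]$. Let $B/F$ be a quaternion algebra which is split at $i\in\{0,1\}$ real places, and whose discriminant $\mathfrak d$ divides $\n$ and is prime to $\n/\mathfrak d$. Let $R$ be an Eichler order of level $\n/\mathfrak d$. For an open subgroup $U\supset F^\times$ of $\widehat B^\times$, compact modulo the centre, put
\[
X(U)=B^\times\backslash(\mathcal H\times\widehat B^\times)/U,
\qquad X=X(\widehat R^\times\widehat F^\times).
\]
Here $\mathcal H=\mathbb C\setminus\mathbb R$ if $i=1$, and $\mathcal H$ is a point if $i=0$. We add the cusps if $B=M_2(\Q)$.

If $i=1$, then $X$ is a Shimura curve over $F$. Its Jacobian has an optimal quotient $\pi:J\to A$ attached to $f$ (see \cite{Zh}), and the modular degree is
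\[ m_A=\deg(\pi\circ\pi^\vee)^{1/2}. \]
For an elliptic curve $E$ isogenous to $A$ we put $m_E=m_A$. This number divides the degree of every map $X\to E$.

If $i=0$, we assume that $f$ corresponds to an elliptic curve $A=E$. The Brandt module $H_0(X,\Z)=\bigoplus\Z e_j$ has the pairing $\langle e_j,e_l\rangle=w(e_j)\delta_{jl}$, where $w(e_j)$ is the order of the stabilizer of $e_j$ in $B^\times/F^\times$. We put $m_E=\langle v_E,v_E\rangle$, where $v_E$ is a primitive eigenvector for $f$.

We call a finite place \emph{odd} if it does not divide $2$. Our main result is the following.

\begin{theorem}\label{thm:1}
There is a constant $c$, depending only on $F$, with the following property. If $\n$ is not divisible by the square of an odd prime and the order $\OO_f$ is maximal at $2$, then
\[ \ord_2(m_A)\geq\rank A(F)-c\dim A. \]
In particular, $\ord_2(m_E)\geq\rank E(F)-c$ for every modular elliptic curve $E/F$ that is semistable at the odd places, and for every choice of $B$.
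\end{theorem}

There is no hypothesis on the mod $2$ representation or on the reduction above $2$. The prime $2$ may ramify both in $F$ and in the Hecke field. We do not know whether $c$ can be taken to be $0$.

The idea is to add one auxiliary prime to the level for each independent point. Since primes with distinct Frobenius eigenvalues need not detect Dummigan's classes, we take primes whose Frobenius is a nontrivial unipotent element modulo $2$. At such a prime the Taylor--Wiles variable $y$ of \cite{TW} factors as $y=ux$. Global reciprocity shows that $u$ is divisible by $2$, up to bounded torsion, in the conormal module of the Hecke algebra at $f$. The operator $x$ has its image in the old forms, and this replaces Ihara's lemma. The modular degree is then read off from a multilinear function of the elements $u$, so that the factors $2$ accumulate.

The last step is a variant of the congruence modules in higher codimension of Iyengar, Khare and Manning \cite{IKM}. Bounds for adjoint Selmer groups at odd primes that avoid $R=\T$ theorems are obtained, by a different argument, by Khare and Patrikis \cite{KP}.

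Besides the Jacquet--Langlands correspondence, we use the following part of local-global compatibility. Frobenius elements are arithmetic, $t_v$ and $\langle v\rangle$ are the usual Hecke operators, and $\varepsilon$ is the $2$-adic cyclotomic character.

\begin{proposition}[\cite{Car1}, \cite{Tay}]\label{prop:lg}
A Hilbert newform of parallel weight $2$ and central character $\psi$ has a two-dimensional $2$-adic Galois representation of determinant $\varepsilon\psi$. At an odd place $v$, its conductor equals the $v$-part of the level. If $v$ does not divide the level, the trace of Frobenius is the eigenvalue of $t_v$. If $v$ divides the level exactly, the local representation has an unramified quotient of dimension one. Frobenius acts on this quotient by the eigenvalue of the Atkin operator at $v$, and this eigenvalue is $\pm1$ if $\psi=1$.
\end{proposition}

For most elliptic curves the argument gives an explicit bound, with no restriction on the reduction, that exceeds the one Watkins predicted. Let $\omega$ be the number of primes dividing $\n$. Let $\Phi_v$ be the group of rational components of the special fibre of the N\'eron model of $E$ at $v$.

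\begin{theorem}\label{thm:2}
Suppose that $i=1$.
\begin{enumerate}
\item Let $E/F$ be a modular elliptic curve with $E(F)[2]=0$, whose discriminant has odd valuation at some odd place. Then
\[
\ord_2(m_E)\geq\dim\Sel_2(E/F)+\omega-\sum_{v\ \mathrm{odd}}\dim\Phi_v/2\Phi_v-4d-4 .
\]
\item Consider the curves $y^2=x^3+ax+b$, with $a,b\in\OO_F$ satisfying $|a|\le H^2$ and $|b|\le H^3$ in every real embedding. As $H\to\infty$, a proportion tending to $1$ of them are parametrized by Shimura curves and satisfy
\[ 2^{\rank E(F)}\ \big|\ \#\Sel_2(E/F)\ \big|\ m_E \]
for every choice of $B$.
\end{enumerate}
\end{theorem}

\section{Proof of the main theorem}

The proof is divided into several propositions. The first one is pure algebra. Call a family of commuting endomorphisms of a module \emph{regular} if each member is injective on the quotient by the images of any subset of the others.

\begin{proposition}\label{prop:algebra}
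Let $\RR$ be a commutative ring, $M$ an $\RR$-module and $I$ an ideal. Let $u_j,b_j\in I$, for $1\le j\le s$, satisfy $2^\nu(u_j-2b_j)\in I^2$ for some $\nu$. Let $x_1,\dots,x_s$ be commuting $\RR$-linear endomorphisms of $M$ such that the family $y_j=u_jx_j$ is regular. Put $N=M/\sum y_jM$ and $x=x_1\cdots x_s$.

Let $\OO$ be a domain of characteristic zero, and let $\ell:N\to\OO[1/2]$ be additive, with $\ell(IN)=0$ and $\ell(xN)\subset\OO$. Then $\ell(z)\in2^s\OO$ for every $z\in N$ killed by $I$.
\end{proposition}

\begin{proof}
Let $M'$ be the quotient of $M$ by the images of some of $y_2,\dots,y_s$. Both $u_1$ and $x_1$ are injective on $M'$. Hence $x_1$ identifies $M'/u_1M'$ with the kernel of $u_1$ on $M'/y_1M'$, and the family $(u_1,y_2,\dots,y_s)$ is regular. Repeating this, we find that $(u_1,\dots,u_s)$ is regular, and that $x$ identifies $\overline M=M/\sum u_jM$ with the submodule of $N$ killed by all the $u_j$. So $z=xm$, where $m\in\overline M$ is killed by $I$.

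Let $\mathcal K$ be the Koszul algebra on generators $\tilde u_j$ with boundaries $u_j$. Adjoin variables to $\mathcal K$, as in \cite{Tate} and possibly infinitely many, to obtain a differential graded algebra $\mathcal Q$ which is a free resolution of $\RR/I$. The complex $\Hom_\RR(\mathcal K,M)$ is quasi-isomorphic to $\overline M$ placed in degree $s$, and $\mathcal Q$ is semi-free over $\mathcal K$. Therefore
\[
H^s\Hom_\RR(\mathcal Q,M)
=H^s\Hom_{\mathcal K}\bigl(\mathcal Q,\Hom_\RR(\mathcal K,M)\bigr)
=\Hom_\RR(\RR/I,\overline M),
\]
the identification being evaluation at $\pm\tilde u_1\cdots\tilde u_s$. Thus some cocycle $\gamma:\mathcal Q_s\to M$ sends $\tilde u_1\cdots\tilde u_s$ to a lift of $m$.

For $g_1,\dots,g_s\in I$, choose $\tilde g_j\in\mathcal Q_1$ with boundary $g_j$ and put
\[ D(g_1,\dots,g_s)=\ell\bigl(x\gamma(\tilde g_1\cdots\tilde g_s)\bigr)\in\OO. \]
Each $\tilde g_j$ is a cycle of $\mathcal Q/I\mathcal Q$, determined up to a boundary. So $D$ is well defined and additive in each variable. It vanishes if some $g_j\in I^2$, because we can then take $\tilde g_j\in I\mathcal Q$. As $\OO$ has no torsion, it also vanishes if $g_j=u_j-2b_j$. Hence $\ell(z)=D(u_1,\dots,u_s)=2^sD(b_1,\dots,b_s)$.
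\end{proof}

From now on $\OO_f$ is maximal at $2$, and $\n$ is arbitrary unless we say otherwise. If $\OO_f=\Z$, we allow $A$ to be any curve in its isogeny class. Fix a prime $\p\mid2$ of $\OO_f$, with completion $\OO$ and residue field $k$. Let $T\cong\OO^2$ be the $\p$-adic Tate module of $A$, with Galois action $\rho$. Put $V=T/2T$ and $\bar V=T/\p T$, and let $\bar\rho$ be the action on $\bar V$.

By Dickson's classification, the image of $\bar\rho$ is reducible over $\bar k$, or dihedral of twice odd order, or conjugate to $\mathrm{SL}_2(\mathbb F_{2^a})$ with $a\geq2$. We call $\bar\rho$ \emph{large} in the third case. We also call it large in the second case if the associated quadratic extension $K/F$ ramifies at an odd place, and then we fix such a place $v_0$. In all other cases, conditions on $v_0$ are to be ignored.

Put $L_v=T^{I_v}$ if $v$ is odd, where $I_v$ is the inertia group, and put $L_v=0$ if $v\mid2\infty$. For odd $v$, the rank of $L_v$ is $2$, $1$ or $0$ according as $v\nmid\n$, $v\,\|\,\n$ or $v^2\mid\n$. A class in $H^1(F,V)$ is \emph{strict} if at every place $v$ it is represented by an unramified cocycle with values in $L_v/2L_v$.

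\emph{Up to Proposition \ref{prop:key}, we assume that $\bar\rho$ is large. We fix cocycles $P_1,\dots,P_s$ with strict classes, whose reductions $\bar P_l$ restrict to $k$-linearly independent homomorphisms $\ker\bar\rho\to\bar V$.}

Let $W$ be free of rank $2$ over a ring of characteristic $2$. Write $\Gamma W\subset W\otimes W$ for the symmetric tensors, and $t\mapsto t^{(2)}$ for the additive map from $W$ to its Frobenius twist $W^{(2)}$. There is an exact sequence
\[ 0\to\det W\to\Gamma W\to W^{(2)}\to0, \]
in which $t\wedge t'\mapsto t\otimes t'+t'\otimes t$ and $t\otimes t\mapsto t^{(2)}$. For $Y\in\End W$ and $\eta\in\Gamma W$, put $\{Y,\eta\}=(Y\otimes1+1\otimes Y)\eta$. This lies in $\det W$, and
\begin{equation}\label{eq:bracket}
\{1,\eta\}=0,\qquad \{Y,t\otimes t\}=Yt\wedge t,\qquad
\{Y,t\wedge t'\}=\tr(Y)\,t\wedge t'.
\end{equation}
We identify $\det V$ with the trivial module $\OO/2$. A \emph{pair} $(P,\xi)$ consists of cocycles with values in $V$ and $\Gamma V$ that have the same image in $V^{(2)}$. Pairs can be added.

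\begin{proposition}\label{prop:pairs}
Each $P_l$ belongs to a pair $(P_l,\xi_l)$ whose restriction at every place $v$ is a sum of pairs of the following three kinds:
\begin{enumerate}
\item[(a)] the coboundary of $(t,t\otimes t)$, with $t\in V$;
\item[(b)] the unramified pair with value $(t,t\otimes t)$ at Frobenius, with $t\in L_v/2L_v$;
\item[(c)] $(0,\theta)$, where $\theta$ is a homomorphism to $\OO/2$, unramified if $v=v_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $P_l$ is strict, it is everywhere locally the first component of a sum of pairs of kinds (a) and (b). The obstruction to lifting $P_l^{(2)}$ to $\Gamma V$ lies in $H^2(F,\OO/2)=\mathrm{Br}(F)[2]\otimes\OO/2$. It vanishes locally, hence globally. Any lift $\xi_l$ differs from the local ones by pairs of kind (c). Finally, $\Hom(I_{v_0},\OO/2)$ is generated by the quadratic character of $K/F$. Adding a multiple of this character to $\xi_l$ makes $\theta$ unramified at $v_0$.
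\end{proof}

Choose a finite set $S$ of finite places, with $v_0\notin S$, that generates the class group of $F$. We require $S$ to contain all places other than $v_0$ that divide $2\n$ or at which some $\xi_l$ ramifies. Put
\[
\Omega_n=F\bigl(\mu_{2^n},(\OO_{F,S}^\times)^{1/2^n}\bigr),\qquad \Omega=\bigcup_n\Omega_n .
\]
This is a solvable pro-$2$ extension of $F$, unramified at $v_0$.

\begin{proposition}\label{prop:frob}
There are $\phi_1,\dots,\phi_s\in G_\Omega$ such that each $\bar\rho(\phi_j)$ is a nontrivial unipotent element, $\tr\rho(\phi_j)\neq\pm2$, and the matrix $\bigl(\{\rho(\phi_j),\xi_l(\phi_j)\}\bigr)_{j,l}$ is invertible over $\OO/2$.
\end{proposition}

\begin{proof}
Some $\phi\in G_\Omega$ has nontrivial unipotent image. In the dihedral case we take it in $I_{v_0}$. In the other case we use that $\mathrm{SL}_2(\mathbb F_{2^a})$ is perfect.

Let $G'=G_\Omega\cap\ker\bar\rho$. The action of $G_F$ on $\ker\bar\rho/G'$ factors through a pro-$2$ group, while $\bar V$ has no nonzero fixed vector. So there is no nonzero equivariant homomorphism $\ker\bar\rho/G'\to\bar V$, and the $\bar P_l$ stay independent on $G'$. By absolute irreducibility, the vectors $(\bar P_l(g))_l$ with $g\in G'$ span $\bar V^s$ over $k$.

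We have $\bar\rho(\phi)t\wedge t=\mu(t)^2$ for a nonzero linear form $\mu$ on $\bar V$, and $\tr\bar\rho(\phi)=0$. For $g\in G'$, formula \eqref{eq:bracket} gives
\[
\{\rho(g\phi),\xi_l(g\phi)\}-\{\rho(\phi),\xi_l(\phi)\}\equiv\mu(\bar P_l(g))^2\pmod\p .
\]
As $g$ varies, the right sides form vectors that span $k^s$. So there are $\phi_j\in G'\phi$ for which the matrix is invertible.

If $\rho$ is induced from a quadratic extension, then the $\phi_j$ act nontrivially on that extension and have trace $0$. Otherwise the Zariski closure of the image of $\rho$ contains $\mathrm{SL}_2$, and the same then holds for every open subgroup of $G'$. We can therefore move each $\phi_j$ within $G'\phi$, without changing the matrix, until its trace differs from $\pm2$.
\end{proof}

Let $U$ be generated by $\widehat R^\times\widehat F^\times$ and by a group of Atkin--Lehner elements not involving $v_0$. Hecke operators act on homology by the transposes of their usual action on cohomology. Let $\T=\Z_2[t_v,\langle v\rangle:v\nmid2\n]$, and let $\lambda:\T\to\OO$ be the surjection given by $f$. By Chebotarev's theorem, $\lambda$ stays surjective when finitely many places are omitted. Fix $h\ge1$, depending only on $F$, such that every finite $2$-subgroup of $B^\times/F^\times$ has order at most $2^h$.

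For each $n\ge1$, Chebotarev's theorem provides distinct primes $\q_1,\dots,\q_s$ outside $S\cup\{v_0\}$ that split completely in $\Omega_{n+h}$, with Frobenius elements $\phi_{j,n}$ satisfying
\[ \rho(\phi_{j,n})\equiv\rho(\phi_j)\pmod{2^n},\qquad \xi_l(\phi_{j,n})=\xi_l(\phi_j). \]
Write $q_j$ for the norm of $\q_j$, and choose surjections $(\OO_F/\q_j)^\times\to\Z/2^{n+h}$. They kill $\OO_{F,S}^\times$, so together they extend to a character
\[ \psi:\widehat F^\times/F^\times\to(\Z/2^{n+h})^s \]
which is unramified outside the $\q_j$ and trivial at the places of $S$.

Write $U=\widehat F^\times U'$, where $U'$ is the product of a subgroup of $\prod_{v\in S}B_v^\times$ with $\prod_{v\notin S}R_v^\times$. Let $U_0$ consist of the elements $ag$ with $a\in\widehat F^\times$ and with $g\in U'$ upper triangular modulo each $\q_j$. If $d_j$ is the lower right entry of $g$ at $\q_j$, then $ag\mapsto\psi(a)+\sum_j\psi(d_j)$ is a character of $U_0$ extending $\psi$, and we denote it by the same letter. Let $U_1$ be the kernel of $\psi$ modulo $2^n$, and put $\Delta=U_0/U_1\cong(\Z/2^n)^s$.

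Omit the operators at the $\q_j$ from $\T$, and localize at the maximal ideal $\mathfrak m$ of $\bar\rho$:
\[ M_n=H_i(X(U_1),\Z_2)_{\mathfrak m},\qquad N_n=H_i(X(U_0),\Z_2)_{\mathfrak m}. \]
Let $\T_n\subset\End M_n$ be the resulting Hecke algebra. It is reduced, and $\lambda$ induces a surjection $\T_n\to\OO$, whose kernel we call $I_n$. Since $\bar\rho$ is absolutely irreducible, the representations of Proposition \ref{prop:lg} glue to $\rho_n:G_F\to\mathrm{GL}_2(\T_n)$, with $\lambda\circ\rho_n=\rho$ \cite{Car2}. Its determinant is $\varepsilon$ times the $\Delta$-valued character $\psi$.

Let $\tau_j\in I_{\q_j}$ lift a generator of the tame inertia group, and put $y_j=\det\rho_n(\tau_j)-1$. Then $1+y_j$ generates the $j$-th factor of $\Delta$. As $\bar\rho(\phi_{j,n})$ is not scalar, $\T_n^2$ has a basis of the form $\mathbf e_j,\ \phi_{j,n}\mathbf e_j$. We define $u_j\in\T_n$ by
\[ \tau_j\mathbf e_j\equiv u_j\,\phi_{j,n}\mathbf e_j\pmod{\T_n\mathbf e_j}. \]
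It lies in $I_n$, because $\rho$ is unramified at $\q_j$. Finally, let $p:X(U_0)\to X(U)$ be the projection. For $C\subset\{1,\dots,s\}$, let $w_C$ be the product of the Atkin--Lehner involutions $w_j$ of $X(U_0)$ at the $\q_j$ with $j\in C$.

\begin{proposition}\label{prop:factor}
The module $M_n$ is free over $\Z_2[\Delta]$, and $M_n/\sum y_jM_n=N_n$. There are commuting $\T_n$-linear endomorphisms $x_j$ of $M_n$ such that
\[ y_j=u_jx_j,\qquad x_1\cdots x_sN_n\subset\sum_Cw_C\,p^*H_i(X(U),\Z_2). \]
\end{proposition}

\begin{proof}
If $B=M_2(\Q)$ we remove the cusps, which does not change the localized homology. Suppose that $g_0\in U_0$ fixes a point $[\zeta,g]$ of $X(U_1)$. Then $g^{-1}\gamma g\in g_0U_1$ for some $\gamma\in B^\times$ fixing $\zeta$. This $\gamma$ has finite order modulo $F^\times$, so $2^h\psi(g^{-1}\gamma g)=0$, and hence $g_0\in U_1$. Thus $\Delta$ acts freely on $X(U_1)$.

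The eigensystems in degrees other than $i$ are Eisenstein, so they vanish after localization. The Hecke-equivariant Cartan--Leray spectral sequence gives $H_0(\Delta,M_n)=N_n$ and $H_1(\Delta,M_n)=0$. Since $N_n$ is torsion-free, $M_n$ is free over the local ring $\Z_2[\Delta]$.

Fix $j$ and drop it from the notation, writing $\phi$ for $\phi_{j,n}$. Let $\alpha$ be the Atkin operator at $\q$, and put
\[ \sigma=\sum_{a=0}^{q-1}(1+y)^a,\qquad \beta=\tr\rho_n(\phi)-\alpha,\qquad x=\beta-\sigma\alpha . \]
It suffices to check $y=ux$ on the isotypic part of each newform in $M_n\otimes\overline\Q_2$. If $\q$ does not divide the level of the newform, then $u=y=0$. Otherwise $\q$ divides it exactly, and $\alpha$ is a scalar. By Proposition \ref{prop:lg}, in the basis $(\phi-\alpha)\mathbf e,\ \mathbf e$ we have
\[
\phi=\begin{pmatrix}\beta&1\\0&\alpha\end{pmatrix},\qquad
\tau=\begin{pmatrix}1+y&u\\0&1\end{pmatrix}.
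\]
Note that $(1+y)^q=1+y$. The upper right entries in $\phi\tau=\tau^q\phi$ then give $\beta u+1=1+y+u\sigma\alpha$, which says that $y=ux$.

On $N_n$ we have $\sigma=q$, and Proposition \ref{prop:lg} gives $\alpha\beta=q$. So $\alpha$ is invertible there, and $x=(1-\alpha^2)q\alpha^{-1}$. Let $\Theta$ be the push-forward to level prime to $\q$, followed by the pull-back. The usual coset decomposition gives $\alpha=w(\Theta-1)$, and therefore
\[ 1-\alpha^2=\Theta+w\Theta w(1-\Theta). \]
The operators at different $\q_j$ commute, and $\Theta_1\cdots\Theta_s=p^*p_*$. The last assertion follows.
\end{proof}

Fix $\nu\geq1$ such that $2^\nu\nmid\mathrm N(v)^2-1$ for all odd $v\,\|\,\n$.

\begin{proposition}\label{prop:reciprocity}
For every $n$ there are $b_j\in I_n$ with $2^\nu(u_j-2b_j)\in I_n^2$.
\end{proposition}

\begin{proof}
The $\OO$-module $I_n/I_n^2$ is a finite sum of cyclic modules, and each summand not killed by $2^\nu$ maps onto $\OO/2^\nu$. So it suffices to show that $\delta(u_j)\equiv0\pmod2$ for every $\OO$-linear map $\delta:I_n/I_n^2\to\OO/2^\nu$.

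Pushing out $\T_n/I_n^2$ along $\delta$ gives a square-zero extension $\OO'$ of $\OO$ by $\OO/2^\nu$. The representation $\rho_n$ induces a lift $\rho'$ of $\rho$ to $\OO'$. Let $V'$ be the reduction of $\rho'$ modulo $2$. As $\OO$ is torsion-free, the kernel $\mathfrak j$ of $\OO'/2\to\OO/2$ is a copy of $\OO/2$.

Frobenius kills $\mathfrak j$, so the map $V'\to V'^{(2)}$ factors through $V$. Given a pair $(P,\xi)$, the cocycle $P$ thus defines a cocycle with values in $V'^{(2)}$. Choose a cochain $\xi'$ with values in $\Gamma V'$ that lifts both this cocycle and $\xi$. Its coboundary takes values in $\mathfrak j\det V'=\OO/2$, and it defines a class
\[ \Xi(\rho',P,\xi)\in H^2(F,\OO/2). \]
This class is independent of $\xi'$ and additive in the pair. The same definition applies locally, to any lift of $\rho|_{G_v}$ to $\OO'$. Suppose that $\rho'=(1+\kappa)\rho''$ for another local lift $\rho''$, so that $\kappa$ is a cocycle with values in $\End(T)/2^\nu$. Using the same $\xi'$ for both lifts, we get
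\begin{equation}\label{eq:variation}
\Xi(\rho',P,\xi)=\Xi(\rho'',P,\xi)+(\kappa\bmod2)\cup\xi,
\end{equation}
where the cup product is taken with respect to $\{\ ,\ \}$.

We claim that $\Xi(\rho',P_l,\xi_l)$ vanishes at every place $v$ other than the $\q_j$. Outside $S$, $v_0$ and the real places everything is unramified, and the claim follows from $H^2(\widehat\Z,\OO/2)=0$. At the remaining places we treat separately the three kinds of pairs in Proposition \ref{prop:pairs}.

For kind (a), take for $\xi'$ the coboundary of $t'\otimes t'$, where $t'$ lifts $t$.

For kind (c), suppose first that $v\ne v_0$. Then $G_v$ acts trivially on $\det V'$, and $\theta$ lifts to a homomorphism with values in $\det V'$. If $v=v_0$, then $\theta$ and $\det V'$ are unramified, so the class is again zero.

For kind (b), there is nothing to prove if $L_v=0$, and everything is unramified if $L_v=T$. Suppose that $v\,\|\,\n$ is odd. Up to an unramified quadratic twist, $\rho|_{G_v}$ has the form $\left(\begin{smallmatrix}\varepsilon&*\\0&1\end{smallmatrix}\right)$. Applying a $\Z_2$-linear section of $\OO'\to\OO$ to the upper right entry, we obtain a lift $\rho''$ of the same form. For this lift, $t$ lifts to a vector fixed by inertia, so $\Xi(\rho'',P,\xi)=0$. Moreover, $\xi$ is the reduction of an unramified class
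\[ \tilde\xi\in H^1(F_v,L_v\otimes L_v)=H^1(F_v,\OO(2)), \]
which is killed by $\mathrm N(v)^2-1$. The pairing $(Y,t\otimes t')\mapsto Yt\wedge t'$ gives an element $\kappa\cup\tilde\xi$ of $H^2(F_v,(\OO/2^\nu)(1))=\OO/2^\nu$. It is killed by $\mathrm N(v)^2-1$, so it is divisible by $2$ by the choice of $\nu$. Its reduction modulo $2$ is the last term of \eqref{eq:variation}. This proves the claim.

At $\q_j$ we apply \eqref{eq:variation} with an unramified lift $\rho''$. The pair $(P_l,\xi_l)$ is unramified there, so the local invariant of $\Xi(\rho',P_l,\xi_l)$ equals $\{\kappa(\tau_j),\xi_l(\phi_{j,n})\}$. Modulo $2$, the matrix $\kappa(\tau_j)=\rho'(\tau_j)-1$ commutes with $\rho(\phi_{j,n})$, which has the cyclic vector $\mathbf e_j$. By the definition of $u_j$, it is therefore the sum of a scalar and $\delta(u_j)\rho(\phi_{j,n})$. Scalars do not contribute, by \eqref{eq:bracket}. The local invariants add up to zero, so
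\[ \sum_j\delta(u_j)\,\{\rho(\phi_j),\xi_l(\phi_j)\}=0\quad\text{in }\OO/2 \]
for every $l$. By Proposition \ref{prop:frob}, each $\delta(u_j)$ is divisible by $2$.
\end{proof}

An \emph{eigenpair} $(z,\ell)$ on $X(U)$ consists of an element $z\in H_i(X(U),\Z_2)$ killed by $\ker\lambda$ and a $\T$-linear map $\ell:H_i(X(U),\Z_2)\to\OO$.

\begin{proposition}\label{prop:key}
Every eigenpair on $X(U)$ satisfies $\ell(z)\in2^s\OO$.
\end{proposition}

\begin{proof}
For each $n$ we have $\ell p_*w_Cw_{C'}p^*=G_{CC'}\ell$, where
\[ G=\bigotimes_{j=1}^s\begin{pmatrix}q_j+1&a_{\q_j}\\a_{\q_j}&q_j+1\end{pmatrix}. \]
As $n\to\infty$, the determinant of the $j$-th factor tends to $4-(\tr\rho(\phi_j))^2\neq0$. For large $n$, the $\T_n$-linear maps
\[ \ell_n=\sum_C(G^{-1})_{\emptyset C}\,\ell p_*w_C:N_n\to\OO[1/2] \]
are therefore defined and have uniformly bounded denominators. They satisfy $\ell_np^*=\ell$, and $\ell_nw_Cp^*=0$ for $C\neq\emptyset$. By Proposition \ref{prop:factor}, $\ell_n(x_1\cdots x_sN_n)\subset\OO$.

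We now patch along a nonprincipal ultrafilter $\mathcal U$ on the integers $n$, as in \cite{Sch}. Let $\mathfrak a$ be the maximal ideal of $\Lambda=\Z_2[[y_1,\dots,y_s]]$, and put
\[
M=\varprojlim_t\prod_{\mathcal U}M_n/\mathfrak a^tM_n,\qquad
N=\varprojlim_t\prod_{\mathcal U}N_n/2^tN_n .
\]
The $t$-th ultraproduct defining $M$ is flat, hence free, over the finite local ring $\Lambda/\mathfrak a^t$, and it is the reduction of the next one. So $M$ is the completion of a free $\Lambda$-module, that is, $M\cong N[[y_1,\dots,y_s]]$ as a $\Lambda$-module. In particular, the family $(y_j)$ is regular on $M$, with quotient $N$.

The ring $\RR=\prod_n\T_n$ acts on $M$. Let $I=\prod_nI_n$. The elements $u_j$, $b_j$ and the operators $x_j$ for varying $n$ define elements of $I$ and endomorphisms of $M$, with $y_j=u_jx_j$.

Each $\T_n$ is a quotient of the universal ring for deformations of $\bar\rho$ unramified outside $2\n\q_1\cdots\q_s$. Each $\q_j$ adds at most $4$ to the dimension of its tangent space. So $\T_n$ is a quotient of a power series ring over the Witt vectors of $k$, in a number of variables independent of $n$. As $\OO$ is regular, the number of generators of $I_n$ is bounded as well. Hence $I^2=\prod_nI_n^2$, and $2^\nu(u_j-2b_j)\in I^2$.

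Proposition \ref{prop:algebra} now applies to the limit of the $\ell_n$ along $\mathcal U$ and to the element $(p^*z)_n\in N$. The value of the former on the latter is $\ell(z)$.
\end{proof}

Next we use the Atkin--Lehner involutions, in the manner of \cite{CE} and \cite{DK}. If $\bar\rho$ is not large we put $s=0$, so that Proposition \ref{prop:key} holds trivially.

\begin{proposition}\label{prop:AL}
If $i=1$, every eigenpair on $X$ satisfies $\ell(z)\in2^{s+\omega-4}\OO$. If $i=0$, then $\ord_2\langle v_E,v_E\rangle\geq s+\omega-h-2$.
\end{proposition}

\begin{proof}
The Atkin--Lehner group $(\Z/2)^\omega$ acts on the $f$-isotypic homology by a character. Let $W$ consist of the elements in the kernel of this character that do not involve $v_0$, so that $\#W\geq2^{\omega-2}$. Let $\varphi:X\to X/W=X(U)$ be the quotient map.

Suppose that $i=1$. Then $\varphi^*\varphi_*=\sum_{w\in W}w$, while $z$ and $\ell$ are $W$-invariant. The square of a loop in $X/W$ that avoids the branch points lifts to a loop in $X$. So the cokernel of $\varphi_*$ is killed by $2$, and $\ell'=2\ell\varphi^*/\#W$ takes values in $\OO$. For the same reason, $z'=2\varphi_*z/\#W$ has integral intersection number with every class, so it is integral by Poincar\'e duality. Proposition \ref{prop:key} gives $4\ell(z)/\#W=\ell'(z')\in2^s\OO$.

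Suppose that $i=0$. Then $\langle v_E,-\rangle=\ell'\varphi_*$ for an integral form $\ell'$. The coefficient of $\varphi_*v_E$ at a point $e'$ is
\[ \ell'(e')\sum_{\varphi(e)=e'}\frac1{w(e)}=\ell'(e')\,\frac{\#W}{w(e')}. \]
So $z'=2^h\varphi_*v_E/\#W$ has coefficients in $\Z_2$, and we apply Proposition \ref{prop:key} to $(z',\ell')$.
\end{proof}

Put $r=\rank A(F)/\dim A$, the rank of the $\OO$-module $A(F)\otimes_{\OO_f}\OO$. Recall that at an odd place the Kummer class of a point in $H^1(F_v,T)$ is torsion.

\begin{proposition}\label{prop:small}
Suppose that $\n$ is not divisible by the square of an odd prime, and that $\bar\rho$ is not large. Then $r\le\omega+c_1$, where $c_1$ depends only on $F$.
\end{proposition}

\begin{proof}
We extend scalars to $\bar k$. Inertia at the odd places is unipotent, and in the dihedral case its image lies in the subgroup of odd order. So the semisimplification of $\bar V$ is unramified at the odd places. Its constituents are characters of odd order, or are induced from such characters of quadratic extensions unramified at the odd places. By class field theory, they belong to a finite set depending only on $F$. For each of them, the classes in $H^1$ that are unramified at all odd places form a space of bounded dimension.

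Let $\mathcal S\subset H^1(F,\bar V)$ be spanned by the Kummer classes, so that $r\le\dim\mathcal S$. These classes are unramified at the odd places not dividing $\n$. For odd $v\mid\n$, let $\bar L_v\subset\bar V$ be the reduction of the line $L_v$. The image of $\mathcal S$ in $H^1(F_v,\bar V/\bar L_v)$ is unramified, because $H^1(I_v,T/L_v)$ is torsion-free.

If $\bar V$ is irreducible, the restriction of $\mathcal S$ to $I_v$ therefore lies in the line $\Hom(I_v,\bar L_v)$, and the bound follows.

Otherwise there is an exact sequence $0\to\chi\to\bar V\to\chi'\to0$. Let $\mathcal S_1\subset H^1(F,\chi)$ be the preimage of $\mathcal S$, and let $\mathcal S_2\subset H^1(F,\chi')$ be its image. Both are unramified at the odd places not dividing $\n$. Let $v\mid\n$ be odd. If $\bar L_v=\chi$, then $\mathcal S_2$ is unramified at $v$. If not, then $\chi\to\bar V/\bar L_v$ is an isomorphism, and $\mathcal S_1$ is unramified at $v$. So $v$ adds at most $1$ to $\dim\mathcal S_1+\dim\mathcal S_2$.
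\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We first show that, for each $\p\mid 2$, we can arrange $s+\omega\geq r-c_2$ with $c_2$ depending only on $F$. If $\bar\rho$ is not large, this is Proposition \ref{prop:small}.

If $\bar\rho$ is large, then $A(F)\otimes\OO$ is free of rank $r$. Consider the natural map
\[
A(F)\otimes\OO\to\bigoplus_{v\mid2\infty}A(F_v)\otimes\OO/2\ \oplus\bigoplus_{v\mid\n,\ v\ \mathrm{odd}}H^1(I_v,T)_{\mathrm{tors}},
\]
with tensor products over $\OO_f$. The first sum has at most $\sum_{v\mid2\infty}\dim_kH^1(F_v,\bar V)$ generators, and this number is bounded by some $c_3$ depending only on $d$. Each term of the second sum is cyclic. By the theory of elementary divisors, the kernel contains a direct summand of $A(F)\otimes\OO$ of rank at least $r-\omega-c_3$. A basis of this summand gives strict classes with independent reductions in $H^1(F,\bar V)$.

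Restriction to $\ker\bar\rho$ has kernel $H^1(\operatorname{im}\bar\rho,\bar V)$. This is zero in the dihedral case. For $\mathrm{SL}_2(\mathbb F_{2^a})$ its dimension is at most $2$: restrict to the Borel subgroup, and note that the torus acts on $\Hom(\mathbb F_{2^a},\bar k)$ through distinct characters. After discarding at most two classes, we obtain $P_1,\dots,P_s$ with $s\geq r-\omega-c_3-2$.

If $i=0$, the theorem now follows from Proposition \ref{prop:AL}. If $i=1$, that proposition gives $\ell(z)\in2^{r-c}\OO$ for all $\p$ and all eigenpairs on $X$, where $c=c_2+4$. The composite
\[ H_1(A^\vee,\Z_2)\xrightarrow{\ \pi^\vee\ }H_1(X,\Z_2)\xrightarrow{\ \pi\ }H_1(A,\Z_2) \]
is a map of free modules of rank $2$ over $\OO_f\otimes\Z_2$. At each $\p$ its matrix entries have the form $\ell(z)$, so it is divisible by $2^{r-c}$. Its determinant over $\Z_2$ is $m_A^2$ up to a unit, and hence $\ord_2(m_A)\geq(r-c)\dim A$.
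\end{proof}

\begin{remark}
We used the Hecke algebra over $\Z_2$, rather than over $\OO$, so that congruences between $f$ and its own conjugates are not counted. This is why the extension $\OO'$ in Proposition \ref{prop:reciprocity} need not split. Our argument does not cover orders $\OO_f$ that are not maximal at $2$.
\end{remark}

\section{Proof of Theorem \ref{thm:2}}

\begin{proof}[Proof of Theorem \ref{thm:2}]
(1) The hypotheses imply that $\bar\rho$ has image $\mathrm{SL}_2(\mathbb F_2)$, and that $K=F(\sqrt{\operatorname{disc}E})$ ramifies at an odd place. So $\bar\rho$ is large, and restriction to $\ker\bar\rho$ is injective on $H^1(F,E[2])$.

Let $v$ be odd. Multiplication by $2$ is surjective on the points of the identity component over the maximal unramified extension of $F_v$, and its kernel there is $L_v/2L_v$. A Selmer class is therefore strict if it vanishes at the places above $2\infty$ and has trivial image in $\Phi_v/2\Phi_v$ for all odd $v$. Moreover,
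\[ \sum_{v\mid2\infty}\dim E(F_v)/2E(F_v)\le\sum_{v\mid2}\bigl([F_v:\Q_2]+2\bigr)+d\le4d. \]
So we can take
\[ s\geq\dim\Sel_2(E/F)-\sum_{v\ \mathrm{odd}}\dim\Phi_v/2\Phi_v-4d . \]
As at the end of the proof of Theorem \ref{thm:1}, Proposition \ref{prop:AL} gives $\ord_2(m_E)\geq s+\omega-4$.

(2) By \cite[Theorem~5]{FLS}, the elliptic curves over $F$ that are not modular have only finitely many $j$-invariants, so they have density zero. By Hilbert's irreducibility theorem, the curves with a rational point of order two also have density zero.

Let $n_1$ be the number of places $v\nmid6$ at which $4a^3+27b^2$ has valuation $1$. At these places the reduction is multiplicative and $\Phi_v=0$. Let $n_2$ be the number of odd places of additive reduction. The dimension of $\Phi_v/2\Phi_v$ is at most $1$ at multiplicative places and at most $2$ at additive places. Hence
\[ \omega-\sum_{v\ \mathrm{odd}}\dim\Phi_v/2\Phi_v\geq n_1-n_2 . \]

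A place $v\nmid6$ of norm $q$ contributes to $n_1$ for a set of pairs $(a,b)$ of density $(q-1)^2/q^3$. These conditions are independent for distinct places, and the sum of their densities diverges. So $n_1$ exceeds any given bound on a set of density one.

Additive reduction at $v\nmid6$ forces $v$ to divide both $a$ and $b$. The number of such pairs with $ab\ne0$ is $O(H^{5d}/q^2)$ uniformly in $v$, while the total number of pairs has order $H^{5d}$. So $n_2$ has bounded average over the pairs with $ab\neq0$.

It follows that $n_1-n_2\geq4d+4$ for a proportion of the curves tending to $1$. Such a curve has a multiplicative place, so an algebra $B$ with $i=1$ exists whatever the parity of $d$. Its discriminant has valuation $1$ at an odd place. Outside the two sets of density zero above, part (1) applies and gives
\[ \ord_2(m_E)\geq\dim\Sel_2(E/F)\geq\rank E(F). \qedhere\]
\end{proof}

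\end{document}
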